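\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\title{Decomposing complete graphs into arbitrary trees of prescribed sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for every $\eps>0$ and all large $n$, the complete graph $K_n$ decomposes into any $n$ trees whose sizes are the scores of a tournament in which every cut has at least an $\eps$-fraction of its edges in each direction. There is no restriction on the degrees of the trees. Regular tournaments give Ringel's conjecture for trees that need not be isomorphic. The theorem also implies that stars are asymptotically the hardest trees to pack into a complete graph. In particular, the Tree Packing Conjecture of Gy\'arf\'as holds asymptotically for all trees.
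\end{abstract}
\maketitle

\section{Introduction}

Graphs $H_1,\dots,H_t$ \emph{pack} into a graph $G$ if $G$ contains edge-disjoint copies of them, and they \emph{decompose} $G$ if these copies use every edge. Work on packing large graphs has been driven by two conjectures about trees, due to Gy\'arf\'as (see~\cite{GL}) and to Ringel~\cite{Ri}.

\begin{conjecture}[Tree Packing Conjecture]\label{c:G}
Any trees $T_1,\dots,T_n$ with $v(T_i)=i$ decompose $K_n$.
\end{conjecture}

\begin{conjecture}\label{c:R}
For every tree $T$ with $n$ edges, $2n+1$ copies of $T$ decompose $K_{2n+1}$.
\end{conjecture}

B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT} proved approximate versions of both conjectures for trees of bounded degree. Joos, Kim, K\"uhn and Osthus~\cite{JKKO} obtained the exact versions for such trees and large $n$. The degree bound was raised to $cn/\log n$, first for approximate packings~\cite{FS,ABHP} and then for decompositions~\cite{ABCT,ABCHPT}. In these results the trees may differ in shape and in size.

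Less is known without a degree bound. Montgomery, Pokrovskiy and Sudakov~\cite{MPS} and Keevash and Staden~\cite{KS} proved Conjecture~\ref{c:R} for large $n$, but their theorems concern copies of a single tree. In Conjecture~\ref{c:G}, Bollob\'as~\cite{Bo} packed the smallest $n/\sqrt2$ trees, and noted that the Erd\H os--S\'os conjecture (now a theorem, see~\cite{RS,Wo}) gives $\sqrt3n/2$. Janzer and Montgomery~\cite{JM} packed the largest $cn$ trees. They suggested an approximate version for all trees as a further goal.

Our result places the two conjectures in one family. Call a sequence $(e_1,\dots,e_n)$ of integers \emph{$\eps$-strong} if its sum is $\binom n2$ and
\begin{equation}\label{e:strong}
\sum_{i\in A}e_i\ge\binom{|A|}2+\eps|A|(n-|A|)\qquad\text{for all }A\subseteq[n].
\end{equation}
By Landau's theorem~\cite{La}, the $0$-strong sequences are the score sequences of tournaments. The last term asks that every cut has an $\eps$-fraction of its edges in each direction. Conjecture~\ref{c:G} corresponds to transitive tournaments ($\eps=0$), and Conjecture~\ref{c:R} to regular ones ($\eps=\frac12$).

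\begin{theorem}\label{t:main}
For every $\eps>0$ there is $n_0$ such that the following holds for $n\ge n_0$. If $T_1,\dots,T_n$ are trees and $(e(T_1),\dots,e(T_n))$ is $\eps$-strong, then $T_1,\dots,T_n$ decompose $K_n$.
\end{theorem}

Apart from $\eps$, no weaker condition on the sizes can suffice. Indeed, $j$ edge-disjoint stars in $K_n$ have at most $\binom j2+j(n-j)$ edges, so the sizes of $n$ stars that decompose $K_n$ are $0$-strong.

The theorem applies, for instance, to any $n$ trees with $\binom n2$ edges in total whose sizes lie between $(\frac14+\eps)n$ and $(\frac34-\eps)n$. Thus, for large $n$, the trees in Conjecture~\ref{c:R} may all be different. For approximate packings we need no room in~\eqref{e:strong}, and the number of trees is arbitrary.

\begin{corollary}\label{c:stars}
For every $\eps>0$ and all large $n$, if stars with $e_1,\dots,e_t$ edges pack into $K_n$, then any trees with $e_1,\dots,e_t$ edges pack into $K_{\lfloor(1+\eps)n\rfloor}$. In particular, any trees $T_1,\dots,T_n$ with $v(T_i)=i$ pack into $K_{\lfloor(1+\eps)n\rfloor}$.
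\end{corollary}

We do not prove Conjecture~\ref{c:G} itself. The case $\eps=0$ is discussed in Section~\ref{s:end}.

\section{Outline of the proof}

A vertex of large degree cannot be placed at random, since it might overload its image. We therefore group the trees into small \emph{clusters} in which the large degrees nearly agree. A cluster of $k$ trees gets $k$ vertices of $K_n$, and its large-degree vertices are placed on them cyclically. Each vertex of $K_n$ then carries the equivalent of one tree.

If almost all tree vertices are leaves of very large stars, then Hall's theorem embeds these leaves, and Hall's condition comes from~\eqref{e:strong}. Otherwise we proceed in three steps.
\begin{itemize}[leftmargin=*]
\item We view each tree as a mixture of a star and a path. A decomposition of a complete graph of bounded order into stars and paths then serves as a template for a fractional packing.
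\item The nibble method turns the fractional packing into an almost perfect packing.
\item We complete the packing by moving leaves, or the inner vertices of short bare paths.
\end{itemize}

The template is the known solution of Conjecture~\ref{c:G} for stars and paths~\cite{GL,ZL}, based on the half-complete graphs also used by Fishburn~\cite{Fi}. Distinguishing large stars, scattered leaves and bare paths follows~\cite{MPS,KS}. Finishing with leaves by orienting the leftover graph is an idea from~\cite{JKKO,ABCT}. Anchoring bare paths at fixed pairs of vertices, and correcting parities with leaves, are ideas from~\cite{ABCHPT}.

\begin{center}
\begin{tabular}{|l|l|l|}\hline
Statement & Proved in & Uses\\\hline
Theorem~\ref{t:main} & Section~\ref{s:main} & Lemmas~\ref{l:many} and~\ref{l:few}\\
Lemma~\ref{l:many} (many loose vertices) & Section~\ref{s:many} & Lemmas~\ref{l:almost} and~\ref{l:corr}\\
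Lemma~\ref{l:corr} (correction) & Section~\ref{s:corr} & \\
Lemma~\ref{l:almost} (almost packing) & Section~\ref{s:almost} & Lemma~\ref{l:nibble}\\
Lemma~\ref{l:few} (few loose vertices) & Section~\ref{s:few} & Lemma~\ref{l:many}\\\hline
\end{tabular}
\end{center}

\section{Proof of the main theorem (Theorem~\ref{t:main})}\label{s:main}

From now on the vertices of the host graph are called \emph{points}. Let $L(n)=\lceil\exp((\log n)^{1/8})\rceil$. A leaf is \emph{$n$-bound} if its neighbour is adjacent to more than $n/L(n)^2$ leaves. All other vertices of a tree are \emph{$n$-loose}. We omit $n$ when it is clear.

\begin{lemma}\label{l:many}
For all $\eps,\beta_0>0$ and large $n$, any $n$ trees with $\eps$-strong sizes and at least $\beta_0n^2$ loose vertices in total decompose $K_n$. If at most three vertices of each tree are marked, we can ensure that no point receives more than ten marked vertices.
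\end{lemma}

\begin{lemma}\label{l:few}
For every $\eps>0$ there is $\beta>0$ such that, for large $n$, any $n$ trees with $\eps$-strong sizes and at most $\beta n^2$ loose vertices in total decompose $K_n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $\beta$ from Lemma~\ref{l:few}. If that lemma does not apply, use Lemma~\ref{l:many} with $\beta_0=\beta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:stars}]
We may assume that $\eps\le1$ and, after adding a point, that $n$ is odd. Orient the stars away from their centres and extend this to a tournament. Add $q=2\lfloor\eps n/4\rfloor$ new points, and give every pair containing a new point weight $\frac12$ in each direction. The weighted out-degrees are integers.

One side of any cut $(A,A^c)$ contains at least $q/2$ new points. So the weight leaving $A$ is at least $\frac q4\min(|A|,|A^c|)$, and the out-degrees are $(\eps/20)$-strong. For each point $v$, glue together at one vertex the trees whose stars are centred at $v$. Extend the result to a tree whose size is the out-degree of $v$, and apply Theorem~\ref{t:main}.
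\end{proof}

\section{Notation and preliminaries}

\subsection{Basic notation and tools}
We assume $\eps<\frac12$ and write $e_i=e(T_i)$. By~\eqref{e:strong} we have $\eps(n-1)\le e_i\le(1-\eps)(n-1)$. The notation $a\ll b$ means that $a$ is sufficiently small in terms of $b$ and all larger constants. \emph{With high probability} means with probability $1-n^{-\omega(1)}$, so polynomially many such events hold simultaneously.

Besides Hall's theorem, K\"onig's edge-colouring theorem and the inequalities of Chernoff, Hoeffding and McDiarmid, we use the following facts.
\begin{itemize}[leftmargin=*]
\item (Birkhoff.) A non-negative matrix with row and column sums at most $1$ is the expectation of a random matching between its rows and columns.
\item (Hardy--Littlewood--P\'olya.) If $\sum_{i\in A}x_i\ge\binom{|A|}2$ for all $A\subseteq[n]$, with equality for $A=[n]$, then $x$ is the image of $(0,1,\dots,n-1)$ under a doubly stochastic matrix.
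\item (Hakimi~\cite{Hak}.) Let $t(v)$ be integers with sum $e(\Gamma)$. The graph $\Gamma$ has an orientation with out-degrees $t(v)$ if every vertex set $A$ spans at most $\sum_{v\in A}t(v)$ edges.
\item (Haxell~\cite{Hax}.) If the vertices of a graph of maximum degree at most $\Delta$ are partitioned into classes of size at least $2\Delta$, then some independent set meets every class.
\item (Kahn~\cite{Ka}.) For fixed $r$, a hypergraph with edges of size at most $r$, degrees at most $\Delta$ and codegrees $o(\Delta)$ has chromatic index at most $(1+o(1))\Delta$. Multiple edges may be allowed, by giving each edge a private vertex.
\item (Freedman~\cite{Fr}.) Let $X_1,X_2,\ldots\in[0,R]$ be adapted random variables whose conditional expectations have sum $Y\le m$. Then $|\sum X_j-Y|\ge t$ with probability at most $2\exp(-t^2/(2R(m+t)))$.
\end{itemize}

\subsection{Matchings in weighted hypergraphs}
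The \emph{load} of a vertex, or of a pair of vertices, is the total weight of the edges containing it. We derive the form of the nibble that we need by random splitting, as Alon and Yuster~\cite{AY} did for a similar statement.

\begin{lemma}\label{l:nibble}
Fix $r$ and $C$. Consider a hypergraph on at most $n^3$ vertices, with edges of size at most $r$ and weights $\omega\ge0$. Suppose that vertices have load at most $1$ and pairs have load at most $(\log n)^{-5r-5}$. Call a function $f\ge0$ on the edges a \emph{test} if $f(e)\le C|e\cap U_f|$ for some set $U_f$ of at most $Cn$ vertices. Given at most $n^5$ tests, there is a matching $\mathcal M$ such that each of them satisfies $\sum_{e\in\mathcal M}f(e)\ge\sum_e\omega(e)f(e)-o(n)$.
\end{lemma}

\begin{proof}
Colour the vertices at random with $g=\lceil\log^2n\rceil$ colours. Put $\omega'(e)=g^{|e|-1}\omega(e)$ if $e$ is monochromatic, and $\omega'(e)=0$ otherwise. Given the colour of $u$, recolouring $u'$ changes the $\omega'$-load of $u$ by at most $g^r$ times the load of $\{u,u'\}$. By McDiarmid's inequality, with high probability the $\omega'$-load of every vertex is within $o(1)$ of its $\omega$-load. The same holds for the sums $\sum_{e\ni u}\omega'(e)f(e)/|e\cap U_f|$ with $u\in U_f$, so $\sum\omega'f=\sum\omega f\pm o(n)$. Moreover, each colour appears at most $2Cn/g$ times in each $U_f$. Fix such a colouring. Pairs have $\omega'$-load $o(1)$.

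Within each vertex class take $\lfloor\Delta\omega'(e)\rfloor$ copies of every edge $e$, for a very large $\Delta$. Apply Kahn's theorem and pick one of the resulting matchings at random. It contains $e$ with probability at least $(1-o(1))\omega'(e)$. The $g$ classes are treated independently, and each contributes at most $2C^2n/g$ to a test. Hoeffding's inequality finishes the proof.
\end{proof}

\subsection{Cores and clusters}\label{s:clusters}
Let $L(n)\le L\le L(n)^3$. Root each tree at a vertex of maximum degree. A vertex set is \emph{closed} if it contains the root and the last common ancestor of any two of its members. Any $s\ge1$ vertices lie in a closed set of size at most $2s$. Each component of the complement of a closed set sends at most two edges to that set.

Every tree $T_i$ has a closed set $K_i$ of at most $3L$ vertices, containing any five prescribed vertices, such that the components of $T_i-K_i$ have at most $n/L$ vertices. We call $K_i$ the \emph{core} and these components the \emph{pieces}.

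Suppose that each core vertex has three non-negative \emph{statistics}, two of which add up to its degree, and that each statistic sums to at most $4n$ over a core. Round values below $n/L^2$ to zero, and the others to powers of $1+1/\log L$. The \emph{type} of $T_i$ records $\lfloor e_iL/n\rfloor$ and the numbers of marked and of unmarked core vertices with each triple of rounded values. There are $\exp(O(\log^7L))=n^{o(1)}$ types.

Group the trees into \emph{clusters} of $k=60L^3$ trees of the same type. Only $n^{o(1)}$ trees are \emph{left over}. Give each cluster its own $k$ points, and index both its points and its trees by $\mathbb Z_k$. We use the word cluster for the points as well. List the core of each tree as $x_1,x_2,\dots$ so that equal indices have equal rounded statistics and marks. Greedily choose integers $0=o_1<o_2<\dots<o_{3L}<k/2$ with distinct differences. Place the vertex $x_j$ of tree $s$ on the point $s+o_j$. This packs the cores of the cluster, and each point receives one vertex of each index.

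Give the root of each leftover tree a point of its own. Place the other core vertices of leftover trees as \emph{guests}, in distinct clusters whose trees have at most $(\frac12+\frac\eps8+o(1))n$ edges. At least $\eps n/5$ trees are that small, so this is possible, even if $\eps n/10$ trees were set aside beforehand. A guest has degree at most $(1-\eps)n/2+1$. We obtain the following properties.
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item\label{K1} Ignoring guests, the sum of a statistic on a point of a cluster is within $o(n)$ of its sum over the core of any tree of that cluster.
\item\label{K2} The core vertices on any point have total degree at most $(1-\eps/5)n$. At most four of them are marked.
\end{enumerate}

\section{Almost packings and the proof of Lemma~\ref{l:many}}\label{s:many}

\subsection{Constants and cases}
Let $L=L(n)$. Given $\eps$ and $\beta$, choose constants with
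\[
1/n\ll1/D\ll1/h\ll1/G\ll\eta\ll\alpha\ll\alpha_1\ll\zeta\ll\gamma\ll\delta\ll\beta,\eps,
\]
where $D$, $h$, $G$ and $\delta G$ are integers. We shall prove the conclusion of Lemma~\ref{l:many}, for every $\beta>0$, in each of the following cases.
\begin{enumerate}[label=(\Roman*),leftmargin=*]
\item At least $\beta n^2$ vertices are adjacent to a leaf.
\item At least $\beta n^2$ loose leaves have a neighbour of degree more than $2D$.
\item There are $\beta n^2$ disjoint paths, each consisting of seven vertices of degree two.
\end{enumerate}

This suffices. Take $\beta=\beta_0/100$ and the corresponding $D$. If there are at least $2\beta n^2$ loose leaves, then either (II) holds, or (I) holds with $\beta/(2D)$ in place of $\beta$. Otherwise delete the bound leaves. The remaining trees have at least $100\beta n^2$ vertices and at most $3\beta n^2$ leaves in total. Delete their leaves, their vertices of degree at least three, and the neighbours of bound leaves. At least $93\beta n^2$ vertices remain, on at most $7\beta n^2$ paths. So (III) holds.

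\subsection{Preparing the trees}
Remove two \emph{spare leaves} from each tree. Choose cores that contain their neighbours and the remaining marked vertices. A piece is \emph{pendant} if it has at most $D$ vertices and only one neighbour in the core.

Extend $K_i$ to a closed set $S_i$ of size $O(n/D)$, the \emph{skeleton}, as follows. In every piece that is not pendant, add the vertices adjacent to the core, and a set of at most a $1/D$-fraction of the vertices that cuts the piece into parts of order at most $D$. Take the closure, and then add every vertex with two neighbours in the set. The components of $T_i-S_i$ are the \emph{twigs}. A twig has at most $D$ vertices. It sends at most two edges to $S_i$, from distinct vertices. It is adjacent to the core only if it is a pendant piece.

The \emph{anchors} of $z\in S_i\setminus K_i$ are its nearest ancestor in $S_i$ and its child in $K_i$, if it has one. The anchor of $z\notin S_i$ is its neighbour in $S_i$, if it has one. For $x\in S_i$ let $a^*(x)$ be the total degree of the vertices anchored at $x$. For $x\in K_i$ let $d(x)$ be the number of pendant pieces at $x$, and call $x$ a \emph{centre} if $d(x)\ge n/L^2$.

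Apply Section~\ref{s:clusters} with the statistics $d$, $\deg-d$ and $a^*$. Merge the leftover trees and the clusters with guests into one \emph{exceptional} cluster of size $n^{o(1)}$. All other clusters, trees and points are \emph{ordinary}.

Number the points $1,\dots,n$. For each $j<n$ choose a new spare leaf. Reserve for it the points $j$ and $j+1$ in its tree, and the two edges joining these points to the image of its neighbour. Only $n^{o(1)}$ of the more than $n$ unused spare leaves would cause a clash, so this can be done greedily. Embed the other spare leaves greedily, at most three on each point. Together with~\ref{K2}, this guarantees the bound on marked vertices.

\subsection{Items, cells and fans}
In Case (I) choose one leaf at each vertex that has one. In Case (II) take the leaves named there. These leaves are the \emph{items}. In Case (III) the middle five vertices $z_1\dots z_5$ of each path form a \emph{unit}, and $z_3$ is its item.

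Discard the items that lie in exceptional trees, in skeletons, or in pendant pieces not attached to a centre. Also discard those adjacent to a core, and those whose seven-vertex path meets a skeleton. In Cases (I) and (II), further discard half of the remaining items of each tree. At least $\beta n^2/3$ items remain. In Case (II) their neighbours lie in skeletons.

In Cases (I) and (II) every point is a \emph{cell} and also a \emph{source}. In Case (III) we split each ordinary cluster into pairs. These pairs are the sources, and the cells are the sources and the single exceptional points. For a source $c$ and a point $y\notin c$, the \emph{fan} $(c,y)$ is the set of edges from $c$ to $y$. An \emph{arc} $c\to c'$ from a source to another cell consists of the fans $(c,y)$ with $y\in c'$. The source of an item is the one that carries its neighbours, so an embedded item uses a fan.

\begin{lemma}[Almost packing lemma]\label{l:almost}
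There is a partial packing that extends the embedding above, respects the reservations and contains all skeletons, and in which each twig is embedded completely or not at all. There are also a set of arcs, on distinct pairs of cells, and for each $i$ three disjoint sets $F_i^1,F_i^2,F_i^3$ of points that are neither used nor reserved in $T_i$, such that the following hold.
\begin{enumerate}[label=\textup{(A\arabic*)},leftmargin=*]
\item\label{A1} Each point lies in at most $\alpha n$ uncovered edges, and carries neighbours of at most $\alpha n$ unembedded twigs. Each tree has at most $\alpha n$ unembedded vertices.
\item\label{A2} Every embedded item uses a fan of an arc, and the edges of arcs are used in no other way. In Case \textup{(III)}, an embedded unit has $z_1,z_5$ on one source (its \emph{outer cell}) and $z_2,z_4$ on another (its \emph{inner cell}). The other two edges between these cells are uncovered, or are used by a \emph{partner} unit with the same outer and inner cells.
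\item\label{A3} Given at most four cells and two trees $T_i,T_j$, at least $\gamma n$ sources in $F^1_i\cap F^1_j$ are joined to all these cells by arcs. The directions may be prescribed, provided that arcs start at sources.
\item\label{A4} Given a source $c$, a point $y\notin c$ and an ordinary tree $T_i$, at least $\gamma n$ embedded items with source $c$ lie on $F^3_i$ and belong to a tree $T_j$ with $y\in F^2_j$.
\item\label{A5} In Case \textup{(III)}, given a source $c$ and three points outside it, at least $\gamma n$ embedded units with outer cell $c$ belong to a tree $T_j$ for which $F^1_j$ contains these points.
\item\label{A6} For $m\le\gamma^3n$, any $m$ trees have at most $\gamma^2mn/50$ embedded items at any $m$ sources.
\end{enumerate}
\end{lemma}

\begin{lemma}[Correction lemma]\label{l:corr}
Given a partial packing as in Lemma~\ref{l:almost}, the trees decompose $K_n$, with the cores and spare leaves in their assigned or reserved positions.
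\end{lemma}

These two lemmas prove Lemma~\ref{l:many}.

\section{Proof of the Correction Lemma}\label{s:corr}

Put each arc into a \emph{reserve} independently with probability $\zeta$, and remove the items embedded on reserve arcs. Call these items \emph{missing}. Throughout, $m(c)$ is the current number of missing items with source $c$. By~\ref{A1}, it is initially within $\alpha n$ of the number of reserve fans at $c$. By Chernoff's inequality we may assume the following.
\begin{itemize}[leftmargin=*]
\item Each point is in at most $2\zeta n$ reserve edges, and each tree has at most $2\zeta n$ missing items.
\item Property~\ref{A3} holds for reserve arcs, with $\zeta^5n$ in place of $\gamma n$.
\item Property~\ref{A5} holds with $\zeta^5n$ for units that have a partner and for which both items are missing.
\end{itemize}
A reserve arc is \emph{intact} until we take one of its edges.

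Steps 1--3 consist of a bounded number of greedy rounds of the following kind. For some $\alpha'\ll\alpha_1$, a round makes at most $\alpha'n^2$ choices. Each choice refers to boundedly many cells and trees fixed earlier, and no cell or tree is referred to more than $\alpha'n$ times in this and the earlier rounds. Each choice has at least $\zeta^5n/2$ options, and any further cell or tree occurs in boundedly many of them.

We reject an option if it needs an arc, a unit or a point of a tree that has already been taken. We also reject it if it involves a cell or tree that has been chosen $\sqrt{\alpha'}n$ times in this round. This excludes $O(\sqrt{\alpha'}n)$ options, so the round can be completed. The next round has parameter $O(\sqrt{\alpha'})$. In the end, each cell and each tree has been involved in at most $\alpha_1n$ operations.

\subsection*{Step 1: the remaining twigs}
Embed the unembedded twigs from the top down. Each vertex has at most two embedded neighbours. Place a vertex of $T_i$ in a new source inside $F_i^1$ that has intact arcs to the cells of these neighbours. In this round a choice counts with multiplicity equal to the degree of the vertex.

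In Cases (I) and (II), now put each remaining spare leaf on one of its reserved points, and go to Step~4.

\subsection*{Step 2: parities in Case (III)}
Let $f_0(c)$ be the number of intact arcs from $c$ to exceptional points. Whenever $m(c)\not\equiv f_0(c)\pmod2$, choose a missing item with source $c$, avoiding overused trees and outer cells. If it belongs to $T_i$, embed it on an intact arc from $c$ to a source in $F^1_i$.

Let $H$ be the graph of uncovered edges, and put $m(c)=0$ for exceptional cells. Switching the spare leaf reserved for $j$ between its two positions changes the parity of $\deg_H$ exactly at $j$ and $j+1$. So we can place these leaves such that
\begin{equation}\label{e:parity}
\deg_H(v)\equiv m(c)\pmod 2\qquad\text{for all cells $c$ and all }v\in c.
\end{equation}
The congruence at the last point is automatic, since both sides have an even sum over all points. From now on we only move vertices of degree two, so~\eqref{e:parity} remains true.

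Let $Y$ be $H$ without the intact arcs. Then $Y$ has even degrees. Since $e(H)=2\sum m(c)$, the number $e(Y)$ is divisible by four. By~\ref{A1} and the choices so far, $\Delta(Y)\le\alpha'n$ for some $\alpha'\ll\alpha_1$.

\subsection*{Step 3: covering $Y$ in Case (III)}
To add a \emph{chord} between points $x$ and $z$, choose a source $c$ with intact arcs to their cells, and add the fans $(c,x)$ and $(c,z)$ to $Y$. These fans form two paths of length two from $x$ to $z$.

First add chords between consecutive points, so that $Y$ is connected. Let $x_1,\dots,x_t$ be every second point on an Euler tour. Then $t$ is even. Choose points $u_1,\dots,u_t$, using each point $O(t/n)$ times, such that each of the \emph{quadrangles}
\[
x_ix_{i+1}u_{i+1}u_i\quad(i\in\mathbb Z_t),\qquad u_iu_{i+1}u_{t-i}u_{t+1-i}\quad(1\le i<t/2)
\]
has four distinct corners. Every side other than the sides $x_ix_{i+1}$ occurs in exactly two quadrangles. Add a chord for each such side. Now $Y$ is partitioned into paths of length two, one for each side of each quadrangle.

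For each quadrangle choose a source $P=\{v,v'\}$ that avoids these four paths and has intact arcs to the cells of the four corners. Go round the quadrangle. For each of its paths $abc$, use the reserve version of~\ref{A5} to choose a unit with outer cell $P$, in a tree $T_j$ with $a,b,c\in F_j^1$ still unused. Re-embed this unit as $vabcv'$. The four units cover the four paths and the fans from $P$ to the corners.

Remove the inner vertices of the four partners, and split the partners into two pairs. For a pair in trees $T_i,T_j$, choose an intact arc $P\to X$ to a source in $F^1_i\cap F^1_j$. Embed the two units on the two perfect matchings of this arc, with inner cell $X$, leaving their items missing. The edges released by a unit and its partner form two fans at $P$.

\subsection*{Step 4: orienting the reserve}
In every case the uncovered edges are now partitioned into fans. (In Cases (I) and (II), direct the edges outside the intact arcs arbitrarily.) Let $\Gamma$ be the digraph of intact arcs between sources. Let $f(c)=O(\alpha_1n)$ count the other uncovered fans with source $c$, and let $w\in\{1,2\}$ be the size of a source.

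The number $t(c)=(m(c)-f(c))/w$ is an integer, by~\eqref{e:parity} if $w=2$. Counting edges gives $\sum t(c)=e(\Gamma)$, and $t(c)$ is within $O(\alpha_1n)$ of the out-degree of $c$ in $\Gamma$.

Every ordered pair of sources is joined in $\Gamma$ by at least $\zeta^5n/2$ directed paths of length two. An arc lies on at most $2n$ such paths. So at least $\zeta^5|A||A^c|/4$ arcs leave any set $A$ of sources. The sum of the out-degrees over $A$ exceeds $\sum_{c\in A}t(c)$ by at most $O(\alpha_1n)\min(|A|,|A^c|)$. Hence $A$ spans at most $\sum_{c\in A}t(c)$ arcs. By Hakimi's theorem we can reorient $\Gamma$ so that each source $c$ has exactly $m(c)$ uncovered fans.

\subsection*{Step 5: the missing items}
At each source, pair the missing items with the uncovered fans. Call each pair a \emph{task}. No source, tree or point occurs in more than $3\zeta n$ tasks.

Consider a task with an item of $T_i$ and the fan $(c,y)$. An \emph{option} for it is an item $z$ as in~\ref{A4} that is still embedded. We can perform the task by moving $z$ to $y$ and putting the missing item in the old place of $z$. Each task has at least $\gamma n/2$ options. The sets $F^2_j$ and $F^3_j$ are still unused. So options for different tasks conflict only if
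\begin{enumerate}[label=(\roman*),leftmargin=*]
\item they move the same item,
\item they put missing items of the same tree on the same point, or
\item they move items of the same tree to the same point.
\end{enumerate}
An option has at most $3\zeta n$ conflicts of each of the first two kinds. To control the third kind, we delete some options.

Fix $y$, and let $W$ be the set of sources of the tasks with point $y$. Call a tree \emph{heavy} if it has more than $\gamma n/10$ embedded items with source in $W$. There are at most $10|W|/\gamma$ heavy trees. By~\ref{A6}, some $c\in W$ has at most $\gamma n/4$ items in heavy trees. Delete these items from the options of the task at $(c,y)$, remove $c$ from $W$, and repeat. A tree retains options only at sources that were in $W$ when it was first not heavy. So it retains at most $\gamma n/10$ options among the tasks with point $y$.

Now every task has at least $\gamma n/4$ options, and every option has at most $\gamma n/8$ conflicts. Haxell's theorem selects compatible options for all tasks. Performing them completes the decomposition.\qed

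\section{Proof of the Almost Packing Lemma}\label{s:almost}

In this section, constants in $O(\cdot)$ depend only on $\eps,\beta,\delta$. The letter $C$ denotes constants that may also depend on $\eta,G,h$, but not on $D$. In an ordinary cluster we use the values of $e_i$ and $d(x)$ from its first tree. For sizes and for centres, these are correct up to a factor $1\pm o(1)$.

\subsection{The template}
By~\eqref{e:strong}, the numbers $(e_i-\eps(n-1))/(1-2\eps)$, formed from the original sizes, satisfy the Hardy--Littlewood--P\'olya condition. So the sequence of sizes is the image of $(0,\dots,n-1)$ under a doubly stochastic matrix with entries at least $2\eps/n$. Merge its columns into $G$ equal \emph{windows}, and average its rows within clusters. For the ordinary trees this gives probability distributions $\nu_i$ on $[G]$, constant on clusters, with
\[
\nu_i(g)\ge\frac\eps G,\qquad\sum_i\nu_i(g)=(1\pm o(1))\frac nG,\qquad\sum_g\nu_i(g)\frac gG=\frac{e_i}n\pm\frac2G .
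\]
Put $\sigma_i=\eta+(1-2\eta)\sum_xd(x)/e_i$, where $x$ runs over the centres of $T_i$, and
\[
s_g=\Big\lfloor\frac{Gh}n\sum_i\nu_i(g)\sigma_i\Big\rfloor .
\]
The items show that $\sum_i(1-\sigma_i)\ge\beta n/4$. Hence $s_g\ge\eta h/2$ and $h-s_g\ge\eps\beta h/5$.

Let $H[l,r]$ be the graph on $\{l,\dots,r\}$ whose edges are the pairs $ab$ with $a+b\ge l+r$. It splits into a spanning star centred at $r$ and $H[l+1,r-1]$. It also splits into the spanning path $l,r,l+1,r-1,\dots$ and $H[l+2,r]$.

Let $M=2Gh+2$, and call the elements of $[M]$ \emph{blocks}. Start from $H[2,M]$. For $g=G,\dots,1$ in turn, split off $s_g$ stars and $h-s_g$ paths. Together with their mirror images under $b\mapsto M+1-b$, these are the stars and paths \emph{of window $g$}. All these graphs together decompose $K_M$ minus a perfect matching.

Let $I_g$ be the interval present at the start of window $g$, and $I'_g$ its mirror image. Thus $|I_g|=2gh+1$, and we end with $I_0=\{M-s\}$, where $s=\sum s_g$. The blocks that are not centres of stars form the interval $N=[s+1,M-s]$, and $|N|\ge\beta M/5$.

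A path edge of window $g$ is \emph{admissible} if $g\ge\eta G$ and it lies in $I_{g-1}$ (in $I'_{g-1}$, for a mirror image). For $g\ge\eta G$, the path edges at a block more than $5h$ from both ends of $I_g$ are admissible. Both ends move by at least $\eta h/2$ per window. So each block is within $5h$ of an end in only $O(1/\eta)$ windows.

Put $J=I_{\delta G}$. Then
\begin{equation}\label{e:J}
\text{every $a\in J$ has at least $\delta M$ admissible edges to }N\setminus J .
\end{equation}
Indeed, let $p=Gh-s$ be the number of paths split off. The path that comes after $j$ others joins $a$ to $M+2+2j-a=s+2+2j\pm\delta M$. If this path is in the middle third of the windows, then $j$ and $p-j$ are at least $\eps\beta M/40$. The edge is then admissible, and it ends in $N\setminus J$ because $M-s=s+2+2p$. There are more than $\delta M$ such paths.

\subsection{Roles}
Each cluster independently chooses a \emph{state} towards each cell $c$ outside it. Given this state, each of its cells independently chooses a \emph{role} towards $c$.
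\begin{itemize}[leftmargin=*]
\item An ordinary cluster chooses the index $j$ of a centre with probability $(1-2\eta)d(x_j)/e_i$. The centres with this index are then \emph{active}. It chooses a dummy index, with no active centres, with probability $\eta$. In both cases a cell chooses a window $g$ according to $\nu_i$, and takes as its role the centre of a uniformly random star of that window. With the remaining probability $1-\sigma_i$, the roles are uniform in $N$.
\item The exceptional cluster chooses a set of active centres, at most one in each tree and one on each point. Each centre $x$ is active with probability $d(x)/n$, and the set is empty with probability at least $\eps/5$. This is possible by~\ref{K2} and Birkhoff's theorem. Points with an active centre have role $\star$. The other roles are uniform in $N$.
\end{itemize}

Let $\rho_y(b)$ be the probability that the cell of $y$ takes role $b$. By the choice of $s_g$, we have $\sum_y\rho_y(b)=(1\pm\eta)n/M$ for every block $b$. Let $\mu_b$ be the probability distribution on points proportional to $\rho_y(b)$. Then $\mu_b\le C/n$, and every non-zero $\rho_y(b)$ is at least $1/C$. Moreover:
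\begin{equation}\label{e:role}
\parbox{0.85\textwidth}{Given all states, the roles are independent. Each lies outside $J$ with probability at least $\frac12$. Unless it is $\star$, it lies in $J$ with probability at least $\eps\delta/2$.}
\end{equation}

Let a centre $x$ lie on $u$, and let $y$ be a point of another cluster. We say that $x$ \emph{owns} $uy$ if $x$ is active towards the cell of $y$, and either $u$ is exceptional or the role of $y$ towards $u$ is a leaf of the star centred at the role of $u$ towards $y$. An edge has at most one owner, and a tree owns at most one edge to $y$.

For an ordinary tree put
\[
q_i(y)=\tfrac12\sum_g\nu_i(g)\big(\rho_y(I_{g-1})+\rho_y(I'_{g-1})\big),
\]
and define $\bar q_i(y)$ in the same way from $I_g$ and $I_g'$. For an exceptional tree put $q_i(y)=\bar q_i(y)=e_i/n$. By~\eqref{e:role}, $q_i(y)\le\bar q_i(y)\le1-\eps\delta/4$. For each centre $x$ of $T_i$,
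\begin{equation}\label{e:own}
(1-3\eta)\frac{d(x)}{e_i}q_i(y)\le\Pr[x\text{ owns }uy]\le(1+\eta)\frac{d(x)}{e_i}\bar q_i(y).
\end{equation}
The states and roles will only be exposed in Section~\ref{s:labels}.

\subsection{Assigning blocks to the pieces}
Each piece of an ordinary tree $T_i$ independently chooses a window $g\ge\eta G$, with probability proportional to $g\nu_i(g)$. Pieces of exceptional trees take $g=G$. The piece then chooses uniformly a path of this window, an admissible edge of the path, and an order $(a,b)$ of its ends. Its vertices $z$ at even depth get the block $b(z)=a$, and the others get $b(z)=b$.

Put $\mu^z=\mu_{b(z)}$, with one modification in Case (III). On exceptional points, replace $\mu^z$ by $5\mu^z$ if $z$ is an item, and by $0$ if $z$ is another vertex of a unit. This changes the total mass by $o(1)$. It preserves the expected number of vertices, and their expected total degree, on every point.

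Let $u_g$ be the ratio of the expected number of items to the expected number of edges in the pieces assigned to window $g$. Then $\eps\beta/4\le u_g\le\frac12$, and $u_g\le\frac16$ in Case (III).

\begin{claim}
There is an assignment with the following properties.
\begin{enumerate}[label=\textup{(B\arabic*)},leftmargin=*]
\item\label{B1} An admissible edge of window $g$ receives $(1\pm O(\eta))(n/M)^2$ edges of pieces. Each of its two ends receives $(1\pm O(\eta))\frac{u_g}2(n/M)^2$ items of these pieces.
\item\label{B2} For all $i$ and $y$, we have $\sum_{z\in Z}\mu_{b(z)}(y)\le(1+O(\eta))|Z|q_i(y)/e_i$ if $Z$ is the set of top vertices of the pendant pieces at a centre of $T_i$. With an extra term $o(1)$, the same holds for each of boundedly many prescribed multisets $Z$ in $T_i-K_i$ whose multiplicities are at most the degrees.
\item\label{B3} Every point $y$ satisfies $\sum_xd(x)+\sum_z\deg(z)\mu^z(y)\ge(1-O(\eta))n$. Here $x$ runs over the centres on $y$, and $z$ over all vertices outside the cores.
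\end{enumerate}
\end{claim}

\begin{proof}
A piece has at most $n/L$ vertices, and a centre has at least $n/L^2$ pendant pieces. So all the relevant counts are concentrated, and it suffices to compute expectations.

A piece of an ordinary tree $T_i$ chooses window $g$ with probability $(1\pm O(\eta))\nu_i(g)gn/(Ge_i)$. This window has $2(h-s_g)$ paths, each with $(1\pm\eta)2gh$ admissible edges. The pieces of $T_i$ have $(1-\sigma_i\pm O(\eta))e_i$ edges. Summing over $i$ gives~\ref{B1}.

Through the unmirrored paths of window $g$, a given vertex of $T_i$ gets a given block $b\in I_{g-1}$ with probability at most $(1+O(\eta))\nu_i(g)n/(2Me_i)$. For an exceptional tree, the total probability of any block is at most $(1+O(\eta))/M$. This gives~\ref{B2}.

If $b$ is more than $5h$ from the ends of $I_g$, the bound for ordinary trees is sharp up to a factor $1\pm O(\eta)$. In this way $b$ receives $(s_g\pm O(\eta h))(n/M)^2$ top vertices of pendant pieces, which matches the $s_g$ stars in which it is a leaf. Together with~\ref{B1}, this shows that the vertices with block $b$ have total degree at least $(M-t_b-O(\eta M))(n/M)^2$. Here $t_b$ is the size of the star centred at $b$, and $t_b=0$ for $b\in N$. So the second sum in~\ref{B3} is at least
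\[
n\sum_b\rho_y(b)(1-t_b/M)-O(\eta n).
\]
If $y$ lies in the cluster of an ordinary tree $T_i$, then both $n\sum_b\rho_y(b)t_b/M$ and the first sum in~\ref{B3} equal $\sigma_ie_i\pm O(\eta n)$. If $y$ is exceptional, the first sum is $n\rho_y(\star)$. In both cases~\ref{B3} follows.
\end{proof}

\subsection{Embedding the skeletons}
A cell is \emph{blocked for $T_i$} if it lies in the cluster of $T_i$, or contains a point used or reserved for its skeleton or spare leaves. A pair of cells is \emph{blocked} if an edge between them is used or reserved for a skeleton or a spare leaf.

Embed the vertices $z$ of the sets $S_i\setminus K_i$, tree by tree and from the top down. Draw the image of $z$ from $\mu^z$, conditioned on being \emph{available}. This means that its cell is not blocked for $T_i$, is in a different cluster from the anchors of $z$, and forms no blocked pair with their cells.

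\begin{claim}\label{c:skel}
With high probability the process succeeds, and the following hold for the vertices that it embeds.
\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=*]
\item\label{S1} Each cell is in at most $Cn/D$ blocked pairs, and is blocked for at most $Cn/D$ trees. The sum of $a^*$ over all skeleton vertices on a point is at most $Cn$.
\item\label{S2} For each of polynomially many prescribed weightings $0\le a(z)\le\deg(z)$, the weight on a point $y$ lies between $\sum_za(z)\mu^z(y)-\eta n$ and $(1+\eta)\sum_za(z)\mu^z(y)+o(n)$.
\item\label{S3} The trees of one cluster put total degree at most $n/\sqrt L$ on any other cluster.
\item\label{S4} For $y,y'$ in different cells, the vertices on $y$ for whose tree the cell of $y'$ is blocked have total degree at most $\eta n$.
\item\label{S5} In Case \textup{(II)}, the bound in~\ref{A6} holds even if all items are counted.
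\end{enumerate}
\end{claim}

\begin{proof}
Stop the process if some cell is in $n/\sqrt D$ blocked pairs. Until then, the unavailable points have mass at most $C/\sqrt D$, so $z$ goes to $y$ with conditional probability at most $(1+\eta)\mu^z(y)$. Freedman's inequality gives the upper bound in~\ref{S2} for any weights that are at most $3n/L$ and have sum $O(n^2)$. Apply this to the degrees inside the skeletons, to the constant $1$, and to $a^*$. Use~\ref{K1} for the cores. We get~\ref{S1}, and the process does not stop.

By~\ref{S1}, the vertices for which a given point $y$ is unavailable have total degree at most $Cn^2/D$. Every other vertex $z$ goes to $y$ with conditional probability at least $\mu^z(y)$. This gives the lower bound in~\ref{S2}.

The remaining statements also follow from Freedman's inequality. In~\ref{S3} the conditional expectations sum to $n^{o(1)}$, and the increments are at most $2n/L$. In~\ref{S4} we expose one tree at a time. Each tree contributes at most $2n/L$, and at most $2n|S_i|(C/n)^2\le C/D$ in expectation. Here the trees from the cluster of $y'$ are covered by~\ref{S3}, and boundedly many trees have a spare leaf there. In~\ref{S5} the conditional expectations sum to at most $3m^2$ by~\ref{B2}. So the failure probability is at most $\exp(-\gamma^3mL)$, which allows a union bound over the $n^{2m}$ choices.
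\end{proof}

Fix such an embedding.

\subsection{Labels}\label{s:labels}
Now expose the states and roles. If the roles of two cells towards each other form an admissible edge of window $g$, then the pair gets a \emph{label}. The label consists of these roles and a random \emph{kind}.
\begin{itemize}[leftmargin=*]
\item In Cases (I) and (II), the kind is \emph{item} in a given direction with probability $u_g/2$.
\item In Case (III), a pair of sources has kind \emph{item} or \emph{link}, each in a given direction with probability $u_g$. A source and an exceptional point have kind item, directed to that point, with probability $5u_g$.
\item With the remaining probability the kind is \emph{plain}.
\end{itemize}

A \emph{slot} is a pair $(i,c)$ with $c$ a cell outside the cluster of $T_i$. It has label $x$ if the centre $x$ of $T_i$ owns the edges to $c$. For $y\in c$, let $\pi_2$ be the sum of $\mu^z(y)$ over the vertices of units in $T_i$ other than items. Let $\pi_1$ be the sum over all other twig vertices of $T_i$ that are not adjacent to the core. By~\eqref{e:own} and~\ref{B2}, the slot has no centre as its label with probability at least $\pi_1+\pi_2+5\delta^2$. Split this event at random. Use the label \emph{single} with total probability $\pi_1+\delta^2$, and \emph{double} with total probability $\pi_2+\delta^2$. Share the rest equally among the labels $1,2,3$.

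The arcs are the unblocked pairs of kind item. The set $F^j_i$ is the union of the cells $c$ that are not blocked for $T_i$ and for which $(i,c)$ has label $j$. Every random choice belongs to a pair of clusters, and different pairs of clusters are independent.

We can now verify~\ref{A3}. At least $\beta n/8$ points lie in ordinary clusters with $1-\sigma_i\ge\beta/8$. Take a source $c$ in such a cluster, other than the clusters of the given cells and trees. Let the exceptional cluster have the empty state towards $c$. Consider the given cells and the cells of the active centres of the two trees. By~\eqref{e:role} and~\eqref{e:J}, with probability $\delta^{O(1)}$ each of them has a role in $J$ towards $c$, and the role of $c$ towards it is an admissible neighbour in $N\setminus J$. A star centred in $J$ has all its leaves in $J$, so neither tree then owns an edge to $c$. Thus all required labels occur with probability $\delta^{O(1)}$. These events are independent for $c$ in different clusters. Hoeffding's inequality and~\ref{S1} give~\ref{A3} with high probability.

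\subsection{A fractional packing of the twigs}
We leave unembedded the pendant pieces that are not attached to a centre. They have $o(n)$ vertices in each tree, and $o(n)$ of them are attached at each point.

Let $\tau$ be any other twig, say in $T_i$. In Case (III), \emph{fold} it by identifying $z_1$ with $z_5$, and $z_2$ with $z_4$, in each unit. The result is a tree. A map $\phi$ from this tree to the points determines a placement of $\tau$, in which $z_5$ and $z_4$ go to the other points of the cells of $\phi(z_1)$ and $\phi(z_2)$.

We need a measure on placements that avoids blocked pairs without accumulating errors along the twig. Let $\tilde\mu^z$ be $\mu^z$, restricted to the cells not blocked for $T_i$ and normalised. Consider an edge $zz'$ of the folded twig. Let $\kappa(v)$ be the $\tilde\mu^{z'}$-mass of the points whose cell forms a blocked pair with that of $v$. Define $\kappa'(v')$ symmetrically. These functions have the same mean $\bar\kappa$, under $\tilde\mu^z$ and $\tilde\mu^{z'}$ respectively. Put
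\[
\chi_{zz'}(v,v')=\begin{cases}0&\text{if the cells of $v$ and $v'$ form a blocked pair},\\1+\kappa(v)+\kappa'(v')-\bar\kappa&\text{otherwise}.\end{cases}
\]
By~\ref{S1} we have $\kappa,\kappa'\le C/D$. The first-order terms cancel, so the average of $\chi_{zz'}$ over either variable is $1\pm C/D^2$. Define
\[
\lambda_\tau(\phi)=\prod_z\tilde\mu^z(\phi(z))\prod_{zz'}\chi_{zz'}(\phi(z),\phi(z')).
\]
Reset this to zero if an edge to the skeleton lies in a blocked pair, or if two vertices among the folded twig and its skeleton neighbours lie in the same cluster.

Sum out the vertices one leaf at a time. Since $D\cdot C/D^2\ll\eta$, we obtain the following.
\begin{itemize}[leftmargin=*]
\item The total mass of $\lambda_\tau$ is $1\pm\eta$.
\item Its marginals on one or two vertices are at most $1+\eta$ times the product of the $\mu^z$.
\item The mass of $\phi(z)=y$ is at least $(1-\eta)\mu^z(y)$, unless $y$ is blocked for $T_i$, shares a cluster with a neighbour of $\tau$, or forms a blocked pair with the anchor of $z$.
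\end{itemize}
By~\ref{S1}, for each $y$ the exceptions in the last statement have total degree at most $Cn^2/D$. They therefore contribute at most $Cn/D$ to $\sum_z\deg(z)\mu^z(y)$.

A placement is \emph{legal} if the labels match it, in the following sense. The slot of a vertex adjacent to a centre $x$ has label $x$. The slot of an identified pair has label double, and the slot of any other vertex has label single. Each edge not at a centre lies in a pair of cells whose roles are the blocks of its ends. The kind of this pair is item (towards the item) for the edges at an item, link (towards the inner cell) for the edges $z_1z_2$ and $z_4z_5$ of a unit, and plain otherwise. When $\lambda_\tau(\phi)>0$, these labels belong to distinct pairs of clusters.

Define a hypergraph whose vertices are the twigs and the following \emph{resources}:
\begin{itemize}[leftmargin=*]
\item the edges of plain pairs, the fans of item pairs, and the two perfect matchings of each link pair;
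\item the slots labelled double, and the pairs $(i,y)$ for which $y$ lies in a slot of $T_i$ labelled single or by a centre.
\end{itemize}
Each legal placement gives a hyperedge, which consists of $\tau$ and the resources it uses. Its weight is
\[
\omega(\tau,\phi)=\lambda_\tau(\phi)/\Pr[\phi\text{ is legal}].
\]
A matching in this hypergraph extends our partial packing and satisfies~\ref{A2}.

\begin{claim}\label{c:loads}
With high probability, all vertices have load at most $1+O(\eta)$, twigs have load at least $1-2\eta$, and pairs have load at most $L^{-1/2}$.
\end{claim}

\begin{proof}
The expected load of a twig is its $\lambda$-mass. For a resource, condition on the choices in its own pair of clusters. Its expected load is then the $\lambda$-mass of the placements that use it with its actual label, divided by the probability of that label. For slots, this ratio is at most $1+O(\eta)$ by~\eqref{e:own}, \ref{B2} and the definition of $\pi_1,\pi_2$.

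Now take points $v,v'$ whose cells have roles $a,b$. By~\ref{B1} and~\ref{S2}, the mass on a resource between them is at most $(1+O(\eta))\theta\rho_v(a)\rho_{v'}(b)$. In Cases (I) and (II) we get $\theta=u_g/2$ for a fan and $\theta=1-u_g$ for a plain edge. In Case (III) a fan or matching between two sources arises from two choices of $\phi$, so $\theta=u_g$. Plain edges there have $\theta=1-4u_g$. At an exceptional point we get $\theta=5u_g$ for a fan. For a plain edge we get $\theta=1-5u_g$, since the ends of units avoid that point. In each case $\theta$ is the probability of the kind, as required.

For concentration we use McDiarmid's inequality, with one variable for each pair of clusters. Let $C'$ denote constants that may depend on $D$. Each twig vertex whose cluster is prescribed reduces the mass by a factor $n^{-1+o(1)}$. Placements of pendant pieces are legal with probability at least $n^{-o(1)}$. So a variable changes their contribution to a load by at most $n^{-1+o(1)}$, and these bounds sum to $n^{o(1)}$. Placements of other twigs are legal with probability at least $1/C'$. The bounds for their contribution sum to at most $C'$, and each is at most $C'/\sqrt L$ by~\ref{S3}. Hence, with high probability, all loads are within $o(1)$ of their expectations.

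Finally, a pair of hypergraph vertices has load at most $n^{-1+o(1)}$, by the same count, unless it consists of a slot resource of some $T_i$ and a resource containing an edge from its cell to a vertex $z\in S_i\setminus K_i$. That pair has load at most $C'\deg(z)/n+n^{-1+o(1)}\le C'/L$.
\end{proof}

\subsection{Applying the nibble}
We apply Lemma~\ref{l:nibble}, after scaling $\omega$ by $1-O(\eta)$. The tests count the embedded vertices of each tree, the embedded twigs attached at each point, the covered edges at each point, and the items and units in~\ref{A4} and~\ref{A5}. Each sum $\sum\omega f$ is $O(n)$. After division by $n$, it satisfies the bounded difference estimates in the proof of Claim~\ref{c:loads}. So it suffices to estimate its expectation.

The first two families of tests are handled by the loads of the twigs. For the edges at a point, the expectation is at least $(1-O(\eta))n$, by~\ref{B3}, \ref{S2} and the lower bound on the marginals of $\lambda_\tau$. This gives~\ref{A1}.

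For~\ref{A4}, consider the items whose neighbours have their block in $J$. By~\eqref{e:J}, \eqref{e:role}, \ref{B1} and~\ref{S2}, the placements that give such an item the source $c$ have $\lambda$-mass at least $\delta^4n$. Write $T_j$ for the tree of the item and $y'$ for its image. Discard a placement if $y$ is blocked for $T_j$, if $y'$ is blocked for $T_i$, if the twig meets the cell of $y$, or if $T_j$ is in the cluster of $T_i$. By Claim~\ref{c:skel} this loses $O(\eta n)$.

Condition on a remaining placement being legal, and on all states. Whether $T_j$ owns an edge to $y$ depends on the roles between one pair of cells, on which legality imposes nothing. The same holds for $T_i$ and $y'$, unless the pair consists of $c$ and the cell of $y'$. In that case its roles form a path edge, so the edge has no owner. By~\eqref{e:role}, the two slots have labels $2$ and $3$ with probability at least $\delta^{O(1)}$. So the expectation of the test is at least $2\gamma n$. The argument for~\ref{A5} is the same, using units whose ends have their block in $J$, and up to three slots of $T_j$.

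Property~\ref{A6} is~\ref{S5} in Case (II). In the other cases a tree has at most one item at each source, and $m^2\le\gamma^2mn/50$.\qed

\section{Trees with few loose vertices (Lemma~\ref{l:few})}\label{s:few}

Let $m_0$ be a large absolute constant such that Lemma~\ref{l:many} holds with $\eps=\beta_0=\frac1{10}$ for all orders $m\ge m_0$. Choose $1/n\ll\beta\ll\xi\ll\eps,1/m_0$, and take cores with $L=L(n)^3$.

In this section a piece is \emph{small} if it has at most $\xi^{-3}$ vertices and only one neighbour in the core. For a core vertex $x$, let $d(x)$ count the small pieces at $x$, and let $\ell(x)$ count those that are single leaves. Call $x$ a \emph{centre} if $\ell(x)\ge n/L^2$. The neighbour of every bound leaf is a centre. The sum of $\deg-d$ over a core is at most $2\xi^3n$.

\subsection{Sorting the trees}
Call a tree \emph{thin} if its core has total degree at most $\xi^2n$. Such a tree has at least $\eps n/2$ loose vertices, so there are at most $2\beta n/\eps$ of them. Every other tree has at least $\xi^2n/2$ small pieces.

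Group the other trees into clusters, using the statistics $d$, $\deg-d$ and $\ell$. If there are more than $\sqrt n$ thin trees, also declare thin the leftover trees of maximum degree at most $\xi^2n$. Let $m$ be the final number of thin trees, and set aside a set $W_0$ of $m$ points. Place the cores of the remaining trees on the other points, as in Section~\ref{s:clusters}.

A cluster is \emph{regular} if it has no guest and its first tree has at most $2\sqrt\beta n$ vertices other than leaves at centres. Each of its trees then has at most $3\sqrt\beta n$ such vertices. Let $U$ be the set of points in regular clusters, and $W$ its complement. In an irregular cluster without a guest, every tree has more than $\sqrt\beta n$ loose vertices. Hence $|W|\le2\sqrt\beta n$.

\subsection{Covering the edges inside $W$ and inside clusters}

\begin{claim}
The complete graph on $W_0$ decomposes into induced subforests of the thin trees, one from each tree, with at most $m_0$ components each. The vertices of any one subforest, and the vertices on any one point, have total degree at most $2\xi n$ in the original trees.
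\end{claim}

\begin{proof}
Thin trees have maximum degree at most $\xi^2n$. Suppose first that $m<m_0$. Split $K_m$ into $m$ matchings. Each thin tree has at least $\eps/(2\xi^2)$ non-leaves. Those in a suitable depth class modulo $3$, with one child each, give a large enough induced matching.

Now let $m\ge m_0$, and put $\Lambda=\xi n/m$. At each vertex of a thin tree keep only a $1/\Lambda$-fraction of the adjacent leaves, rounded up. The pruned tree has more than $m$ edges. Degrees drop by a factor of at most $\Lambda$, and no new leaves arise.

For $1\le s\le m$, the pruned tree has a subtree with between $s$ and $5s/4$ edges in which all but three vertices keep their pruned degree. To see this, take a deepest vertex with at least $s$ edges below it, and a union of its branches with between $s$ and $2s$ edges. If the excess over $s$ is $t$, find in the same way a union of branches at one vertex with between $t/2$ and $t$ edges, and delete it. Do this twice. Mark the at most three vertices at which we have cut.

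The choices $s=\lceil0.39m\rceil$ and $s=\lceil m/2\rceil$ give a smaller and a larger subtree of each thin tree. Switch from the smaller to the larger subtrees one at a time, until there are at least $\binom m2$ edges. Trim the last subtree switched to obtain equality. All sizes lie in $[0.39m,0.63m]$, so they are $\frac1{10}$-strong.

Consider an untrimmed subtree of a tree that was thin from the start. A vertex outside the core has at most $2m/(\xi L)+4\le m/L(m)^2$ leaves in it. So it has at most $\xi m+L(m)^2+3$ leaves that are $m$-bound. There are at least $m/2-1$ such subtrees, and so at least $m^2/10$ vertices are $m$-loose. Lemma~\ref{l:many} gives a decomposition of $K_m$. The original degrees on a point sum to at most $\Lambda m+11\xi^2n$. Those in one subtree sum to at most $1.26\Lambda m+3\xi^2n$.
\end{proof}

Next consider the leftover trees in turn. Let $m_1\le\sqrt\beta n$ be the number of thin and leftover trees. The root of a leftover tree has degree $\Delta\ge\xi^2m_1/\sqrt\beta$. Indeed, either $\Delta>\xi^2n$, or $m_1\le2\sqrt n$ and $\Delta\ge\xi^2n/(3L)$. Cover the edges from its point to $W_0$ and to the earlier leftover roots with neighbours of the root. Choose these neighbours to have degree at most $8n/\Delta$, and to lie in pieces with no other core neighbour. Their total degree is at most $\xi n$ in each tree, and $o(n)$ on each point.

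Then consider the irregular clusters in turn. For each point $y$ of $W$ treated earlier, choose an index $j$. Every tree of the cluster places on $y$ the top vertex of a small piece at $x_j$, unless the edge in question is already covered. This covers all edges from the cluster to $y$. Suitable indices exist, because the trees have the same type and at least $\xi^2n/2$ small pieces each.

Finally, we may assume that in every cluster $d(x_1)\ge n/L^2$, and that $x_1$ is a centre if the cluster is regular. Tree $s$ does not yet use the points $s-1,\dots,s-k/2$. It covers the still uncovered edges from $s$ to these points with top vertices of small pieces at $x_1$. In regular clusters we use leaves for this. Now all edges inside $W$ and inside clusters are covered.

\subsection{Embedding everything except the leaves of regular centres}
Split $U=U_1\cup U_2$ with $|U_1|=\lceil(1-\eps/5)n\rceil$. Then $|U_2|\ge\eps n/6$. Also divide the regular clusters into three almost equal classes, indexed by $\mathbb Z_3$. We proceed in four stages. The first three concern the trees that are not in regular clusters.
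\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Embed greedily into $U_2$ the unembedded neighbours of the vertices embedded so far, except for the top vertices of small pieces in trees that are not thin.
\item Form a bipartite multigraph between the trees and $W$, with one edge for each of these excepted vertices, joining its tree to the point of its parent. By~\ref{K2} and K\"onig's theorem, it has a proper edge colouring with colour set $U_1$. Embed each vertex on its colour.
\item Complete these trees greedily in $U$.
\item For each tree in a regular cluster of class $a$, embed all remaining vertices except the leaves at centres. Do so greedily, on points of class $a+1$.
\end{enumerate}

In the greedy stages we always embed a neighbour of an embedded vertex. It has degree at most $\xi^2n$ and at most $m_0$ embedded neighbours. We avoid the points that have already received vertices of total degree $\xi^2n$ in these stages. The total degree involved is $O(\sqrt\beta n^2)$, so there are at most $\xi n$ such points.

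Stage (b) adds total degree at most $|W|\xi^{-3}$ to a point of $U$. By~\ref{K1}, the core vertices on such a point need $O(\sqrt\beta n)$ edges. So every point of $U$ is always in at most $\xi n$ covered edges. Up to the end of stage (a), every point of $W$ is in $O(\xi n)$ covered edges, and every tree uses $O(\xi n)$ points. After stage (b), no unembedded vertex has a neighbour on $W$. Each greedy step therefore has at least $\eps n/7$ candidates not used by its tree, of which $O(m_0\xi n)$ are excluded. All four stages succeed.

\subsection{The leaves of regular centres}
In a regular cluster let $p_j$ be proportional to $\ell(x_j)$ in the first tree, with sum $1$ over the centres. Write $p(x)=p_j$ for every centre $x$ of index $j$. If $x$ belongs to $T_i$, then it has
\[
\ell'(x)=p(x)(e_i\pm\xi n)
\]
unembedded leaves. The sum of all $\ell'(x)$ is the number of uncovered edges.

Each regular cluster independently draws an index, with distribution $(p_j)$, for each point $v$ outside it. A centre on $u$ \emph{claims} the uncovered edge $uv$ if its index was drawn for $v$ and its tree does not use $v$. A tree claims at most one edge to $v$. Every uncovered edge is claimed. Indeed, trees of regular clusters use no point of $W$, and of two regular clusters at most one has trees that use points of the other. It remains to give each centre $x$ exactly $\ell'(x)$ of the edges that it claims. We verify Hall's condition.

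Let $A$ be a set of centres with $a=\sum_{x\in A}p(x)\le n/2$. Let $w_i\in[0,1]$ be the part of this sum that comes from $T_i$. Apply~\eqref{e:strong} to a random set that contains $i$ with probability $w_i$, and to its complement. Since $\binom t2+\eps t(n-t)$ is convex in $t$, we obtain
\begin{equation}\label{e:demand}
\frac{a^2}2+\frac{\eps an}3\le\sum_{x\in A}\ell'(x)\le an-\frac{a^2}2-\frac{\eps an}3 .
\end{equation}

In expectation, $A$ makes at least $(1-2\xi)an$ claims, and it claims at most $a^2/2$ edges twice. Each point of $U$ is used by at most $\xi n$ trees of other clusters, and $|W|\le\xi n$. So, in expectation, at most $2\xi an$ claims of $A$ concern edges with no other claimant.

These counts depend on at most $2|A|n$ draws, each of which changes them by at most $2k$. Also $a\ge|A|/L^2$. By McDiarmid's inequality, a deviation of $\xi an$ has probability at most $\exp(-|A|n^{1-o(1)})$. By a union bound we may assume that, for every such $A$,
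\begin{enumerate}[label=(\roman*),leftmargin=*]
\item at least $an-a^2/2-4\xi an$ edges have a claimant in $A$, and
\item at most $a^2/2+4\xi an$ edges have all their claimants in $A$.
\end{enumerate}
By~\eqref{e:demand}, (i) gives Hall's condition for $A$, and (ii) gives it for the complement of $A$. The total weight of all centres is at most $n$, so every set of centres is of one of these two forms. This completes the decomposition.\qed

\section{Concluding remarks}\label{s:end}

\subsection{The case $\eps=0$}
It is natural to ask whether any trees whose sizes form a score sequence decompose $K_n$. A positive answer for all large $n$ would imply Conjecture~\ref{c:G} for \emph{every} $n$. Indeed, a counterexample of order $n$ remains one when a star with $n$ edges is added, since that star must use all edges at one point of $K_{n+1}$. So the room in~\eqref{e:strong} cannot be removed without also settling all small cases.

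\subsection{The number of trees}
B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT} conjectured that any trees with at most $n$ edges each, and at most $\binom{2n+1}2$ edges in total, pack into $K_{2n+1}$. Stars of such sizes do pack, by the criterion of Lonc~\cite{Lo}. So Corollary~\ref{c:stars} proves this conjecture asymptotically. By gluing trees together, Theorem~\ref{t:main} gives an exact decomposition whenever the trees can be divided into $2n+1$ groups whose total sizes are $\eps$-strong.

\end{document}
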